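\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\smallskip\noindent\underline{Step #1}: #2\par}

\title[Strichartz estimates under a curvature-dimension condition]{Strichartz estimates under a curvature-dimension condition on the heat semigroup}
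\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bernicot and Samoyeau asked which properties of a heat semigroup force the associated Schr\"odinger group to satisfy Strichartz estimates, possibly with loss of derivatives. We answer this question for the Bakry--\'Emery curvature-dimension condition on compact noncollapsed spaces. In dimension two the condition is sufficient. On every compact Alexandrov surface, hence on every convex surface and every convex planar domain, we prove Strichartz estimates with a loss of $\frac3{2p}+\eps$ derivatives, as well as H\"ormander's sharp bound for spectral clusters. In every dimension $d\geq3$ the condition is not sufficient. We construct a uniform limit of metrics with positive Ricci curvature, as close as we wish to the round sphere, on which no Strichartz or spectral cluster estimate improves on the Sobolev exponent.
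\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

Strichartz estimates express the dispersion of the Schr\"odinger flow as a gain of integrability, and they underlie the Cauchy theory of nonlinear equations at low regularity. If $H$ is the nonnegative Laplacian of a compact space $X$ of dimension $d$, they read
\begin{equation}\label{str}
\|e^{itH}f\|_{L^p([0,1],L^q)}\lesssim\|f\|_{W^{s,2}}:=\|(1+H)^{s/2}f\|_{L^2}.
\end{equation}
A pair $(p,q)$ is called admissible if $p\geq2$, $q<\infty$ and $\frac2p+\frac dq=\frac d2$. As soon as the heat kernel is bounded by $Ct^{-d/2}$, Sobolev embedding gives \eqref{str} for $s>d(\frac12-\frac1q)$, that is $s>\frac2p$ for an admissible pair. The whole problem is to go below this exponent.

On smooth closed manifolds one may take $s=\frac1p$, by Burq, G\'erard and Tzvetkov \cite{BGT} and Staffilani and Tataru \cite{ST}. For smooth boundaries and for Lipschitz metrics, Anton \cite{An} obtained $s>\frac3{2p}$, and Blair, Smith and Sogge \cite{BSS} obtained $s=\frac4{3p}$. Polygons and flat surfaces with finitely many cone points are treated in \cite{BFHM,BFM1}.

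There is a parallel theory for the spectral clusters
$$\E_\lambda:=\mathrm{Range}\ \mathbf 1_{[\lambda,\lambda+1]}(\sqrt H).$$
The heat kernel gives $\|u\|_{L^\infty}\lesssim\lambda^{d/2}\|u\|_{L^2}$ on $\E_\lambda$. The sharp exponent is $\frac{d-1}2$ on smooth manifolds \cite{Ho}, also with a smooth boundary \cite{Gr} and on polygons \cite{BFM2}.

Bernicot and Samoyeau \cite{BS} carried \eqref{str} over to metric measure spaces with Gaussian heat kernel bounds. They need an additional dispersive hypothesis on the wave propagator (see also \cite{Sa}), and they ask whether some hypothesis on the heat semigroup alone would suffice. Gaussian bounds do not, since they survive bi-Lipschitz changes of metric, which can localize waves \cite{Da,SS,BP}. The natural candidate is a lower bound on the Ricci curvature. It can be stated with the semigroup only, and it implies Gaussian bounds, gradient bounds and the Li--Yau inequality.

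\bigskip

This article has two aims:
\begin{itemize}
\item to prove that in dimension two this bound implies Strichartz estimates and sharp cluster bounds, with no smoothness at all;
\item to prove that in higher dimension it implies nothing beyond Sobolev embedding.
\end{itemize}

\bigskip

Let us describe the framework. The space $X$ is compact and carries its Hausdorff measure $\mathcal H^d$. We write $\nabla_X$ for its gradient and $H$ for the generator of its Dirichlet energy. We assume that $X$ is an $\RCD(K,d)$ space for some $K\in\R$, and we then call it a \emph{noncollapsed $\RCD$ space} of dimension $d$ \cite{DG}. Up to mild structural conditions, this is a property of the heat semigroup \cite{AGS,EKS}, which for $K=0$ reads
\begin{equation}\label{BE}\tag{$BE$}
|\nabla_Xe^{-tH}f|^2+\frac{2t}d|He^{-tH}f|^2\leq e^{-tH}|\nabla_Xf|^2 .
\end{equation}
For a closed manifold it means $\Ric\geq K$, and it is stable under noncollapsed limits.

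In dimension two these spaces are exactly the Alexandrov surfaces with curvature bounded below \cite{LS,Pe,ZZ}. They include the boundary of any convex body of $\R^3$ and any bounded convex planar domain. Their cone points may be dense, and their conformal factor may be unbounded in every open set.

\begin{thm}\label{thm1}
Let $X$ be a compact noncollapsed $\RCD$ space of dimension two. If $X$ has a boundary, $H$ may be the Neumann or the Dirichlet Laplacian.
\begin{enumerate}
\item[(a)] For every $\lambda\geq1$ and $u\in\E_\lambda$,
$$\|u\|_{L^\infty}+\lambda^{-1}\|\nabla_Xu\|_{L^\infty}\leq C_X\lambda^{1/2}\|u\|_{L^2}.$$
\item[(b)] Let $2<p<\infty$, $2<q\leq\infty$ and $s>1-\frac2q-\frac1{2p}$. If $\frac1p+\frac1q\leq\frac12$, then \eqref{str} holds. If $\frac2p+\frac1q\leq\frac12$, then it also holds with $e^{it\sqrt H}$ in place of $e^{itH}$.
\end{enumerate}
In particular, \eqref{str} holds for admissible pairs with any $s>\frac3{2p}$.
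\end{thm}

The exponent in (a) is attained on the round sphere. Our second result goes in the opposite direction. Let $g_0$ be the round metric of $\mathbb S^d$.

\begin{thm}\label{thm2}
Let $d\geq3$ and $\eta\in(0,1)$. There is a continuous metric $g$ on $\mathbb S^d$, smooth outside one point, with the following properties.
\begin{enumerate}
\item[(a)] We have $(1-\eta)g_0\leq g\leq(1+\eta)g_0$, and $g$ is a uniform limit of smooth metrics with $\Ric\geq(1-\eta)(d-1)$. In particular $(\mathbb S^d,g)$ is a noncollapsed $\RCD$ space and satisfies \eqref{BE}.
\item[(b)] There is a sequence $\lambda_k\to\infty$ such that, for every $N\geq1$ and every large $k$, some $L^2$-normalized $u_k$ in the range of $\mathbf 1_{[-\lambda_k^{-N},\lambda_k^{-N}]}(H-\lambda_k^2)$ satisfies
$$\min\big(\|e^{itH}u_k\|_{L^q},\|e^{it\sqrt H}u_k\|_{L^q}\big)\gtrsim\Big(\frac{\lambda_k}{(\log\lambda_k)^{45}}\Big)^{d(\frac12-\frac1q)}$$
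for all $|t|\leq1$ and $2\leq q\leq\infty$.
\end{enumerate}
\end{thm}

So on this space \eqref{str} fails for every $p$ and every $s<d(\frac12-\frac1q)$, and the bound $\lambda^{d/2}$ for spectral clusters cannot be improved by any power. In particular, the wave hypothesis of \cite{BS} does not follow from \eqref{BE}. The two theorems together settle the question for the curvature-dimension condition.

\begin{cor}
Let $d\geq2$ and let $(p,q)$ be admissible with $p<\infty$. Every compact noncollapsed $\RCD$ space of dimension $d$ satisfies \eqref{str} with some $s<\frac2p$ if and only if $d=2$.
\end{cor}

Theorem \ref{thm1} also extends the global Cauchy theory of \cite{BGT} on surfaces.

\begin{cor}\label{nls}
Let $X$ be as in Theorem \ref{thm1}, let $n\geq1$ be an integer and let $2n<p<\infty$. For every datum in $W^{1,2}$, the equation $i\partial_tu-Hu=|u|^{2n}u$ has a unique global solution in $C(\R,W^{1,2})\cap L^p_{loc}(\R,L^\infty)$. At each time the flow is Lipschitz on bounded sets of $W^{1,2}$.
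\end{cor}

We know of no earlier improvement of the Sobolev exponent on general Alexandrov surfaces. We do not claim that $\frac3{2p}$ is optimal, and our constants depend on the surface. We also leave open the case of a lower bound on the \emph{sectional} curvature when $d\geq3$.

\bigskip

Let us explain the proofs. The heart of Theorem \ref{thm1} is that a normalized element of $\E_\lambda$ has mass $O(r)$ in a region of size $r$. We use a Morawetz multiplier and Morrey norms, as Perthame and Vega \cite{PV} do for the Helmholtz equation. Here the curvature is only a measure, and estimating its contribution in absolute value costs a fatal factor $\log\lambda$. We remove this factor by including a \emph{signed} angular component of the stress tensor in the bootstrap. This is a wave analog of the classical control of the turning of a geodesic by the total curvature \cite{Re}. The heat semigroup handles the scales below one wavelength. Strichartz estimates then follow from a frequency dependent decomposition, in the spirit of \cite{Ta,An,BSS}.

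For Theorem \ref{thm2}, we use that a lower Ricci bound tolerates H\"older behaviour along a curve, a phenomenon known from the examples of Colding and Naber \cite{CN}. Specifically, the conformal factor $\exp(-c\,\mathrm{dist}^{3/4})$ along a circle has Ricci curvature bounded below when $d\geq3$. Such a ridge guides waves around the circle however weak it is, so we can afford one at every scale. Spectral anomalies of \emph{collapsed} Ricci limits, of a different nature, were found in \cite{DHPW}.

The article is organized as follows. Section \ref{sec:prel} collects the facts we need on the heat semigroup and on isothermal coordinates. The local energy estimate and Theorem \ref{thm1}(a) are proved in Section \ref{sec:energy}. Section \ref{sec:str} deduces the Strichartz estimates, and Section \ref{sec:high} proves Theorem \ref{thm2}.

\section{Definitions and preliminaries}\label{sec:prel}

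Until the end of Section \ref{sec:str}, $X$ is a compact Alexandrov surface. We may assume that it has no boundary. Indeed its double is again such a surface, by Alexandrov's gluing theorem, and Neumann or Dirichlet eigenfunctions extend to even or odd eigenfunctions of the double.

\subsection{Notations}

We write $dA$ for the measure of $X$, $B_X(x,r)$ for its balls, and
$$e(u):=|u|^2+\lambda^{-2}|\nabla_Xu|^2 .$$
In the plane, $\nabla$ and $\Delta$ are the Euclidean operators, $J$ is the rotation by $\frac\pi2$, and $D(\zeta,r)$ is a closed disc. Integrals with no indicated measure are taken with respect to Lebesgue measure $dz$. Polar coordinates centered at $\zeta$ are denoted $(r_\zeta,\theta_\zeta)$, with unit vectors $n_\zeta=\nabla r_\zeta$ and $\tau_\zeta=Jn_\zeta$. We drop the index when the center is clear.

\subsection{The heat semigroup}

The space $X$ is Ahlfors regular. For $0<t\leq1$, its heat kernel and semigroup satisfy \cite{JLZ,AGS}
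$$p_t(x,y)\lesssim t^{-1}e^{-c\,d(x,y)^2/t},\qquad|e^{-tH}f|^2+t|\nabla_Xe^{-tH}f|^2\lesssim e^{-tH}|f|^2 .$$
Let $u\in\E_\lambda$ with $\lambda\geq1$. Then $\tilde u:=e^{H/\lambda^2}u$ belongs to $\E_\lambda$ and has a comparable $L^2$ norm. Covering $X$ by balls of radius $1/\lambda$, we get
\begin{equation}\label{heat}
\|e(u)\|_{L^\infty}\lesssim\lambda^2\sup_x\int_{B_X(x,1/\lambda)}|\tilde u|^2\,dA .
\end{equation}
The same bounds show that $\|f\|_{L^\infty}\lesssim\lambda\|f\|_{L^2}$ if $f$ has its $\sqrt H$-spectrum in $[0,2\lambda]$. It is therefore enough to consider large $\lambda$.

\subsection{Isothermal coordinates}

We use the following structure theorem, due to Reshetnyak \cite{Re} (see also \cite{AB,Ri,LS}). Near each point, $X$ is a planar domain with length element $e^\varphi|dz|$, and
$$dA=e^{2\varphi}dz,\qquad|\nabla_Xu|=e^{-\varphi}|\nabla u|,\qquad H=-e^{-2\varphi}\Delta .$$
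Moreover $-\Delta\varphi$ is the curvature measure of $X$. It is a finite measure, bounded below by $K\,dA$, and its atoms have mass less than $2\pi$.

Fix $b\in[\frac12,1)$ such that all the atoms have mass at most $2\pi(2b-1)$. Let $0<\eps<\min(\frac14,1-b)$ be a parameter, to be chosen in Section \ref{sec:energy}.

\begin{lem}\label{charts}
There are finitely many isothermal charts defined on $D(0,4)$, whose discs $D(0,\frac14)$ cover $X$, and in each of which
$$\varphi(z)=h(z)-\int\log|z-y|\,d\mu(y),\qquad\mu=\beta\delta_0+\nu .$$
Here $h$ is harmonic with $|\nabla h|\leq1$, $\beta\geq0$, $\nu(\{0\})=0$, $|\nu|(\C)\leq\eps$ and $\mu^+(\C)\leq b$. The logarithmic potential of $\nu^-$ oscillates by at most $1$ on $D(0,4)$.
\end{lem}

\begin{proof}
Center a chart at a given point. Let $2\pi\mu$ be the restriction of the curvature measure to a disc so small that $|\nu|(\C)\leq\eps$. Since $\mu^+(\C)<1$, Jensen's inequality shows that $e^{2\varphi}$ is in $L^\gamma$ near $0$ for some $\gamma>1$. We have $\nu^-\lesssim e^{2\varphi}dz$, so the potential of $\nu^-$ is continuous near $0$. It remains to dilate a small enough disc to $D(0,4)$ and to use compactness.
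\end{proof}

\emph{Convention.} In this section and the next, the implicit constants depend on $X$ and $b$, but not on $\eps$ or on the charts. The letter $\CC$ denotes constants which may depend on $\eps$ and on the charts. No constant depends on $\lambda$ or $u$.

In each chart there is $c_0>0$ such that $e^\varphi\simeq c_0\exp(-\int\log|z-y|\,d\mu^+(y))$ on $D(0,4)$. In particular $e^{-\varphi}\leq\CC$. For $\zeta\in\C$ and $r>0$ we set
$$\ell(\zeta,r):=c_0\,r\exp\Big(-\int\log(r+|\zeta-y|)\,d\mu^+(y)\Big),\qquad\Lambda(\zeta,r):=\lambda\,\ell(\zeta,r).$$
So $\ell$ plays the role of the size of $D(\zeta,r)$ in $X$, and $\Lambda$ counts the wavelengths across it. Put $\beta_0=\beta$, and $\beta_\zeta=0$ for $\zeta\neq0$.

\begin{lem}\label{weight}
Let $\ell=\ell(\zeta,r)$ and $D=D(\zeta,r)\cap D(0,4)$.
\begin{enumerate}
\item[(a)] $1-b\leq r\partial_r\log\ell\leq1-\beta_\zeta$, and $\ell(\zeta',r)\simeq\ell$ if $|\zeta-\zeta'|\leq r$.
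\item[(b)] There is a probability measure $\bar\mu$ such that on $D$
$$1\lesssim\frac r\ell\,e^{\varphi}\lesssim\int\Big(1+\frac r{r_y}\Big)^bd\bar\mu(y).$$
\item[(c)] If $1\leq\gamma<2/b$, then $\int_De^{\gamma\varphi}\lesssim_\gamma r^2(\ell/r)^\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (a) is read on the definition. For $z\in D$ we have
$$1\leq\frac{r+|\zeta-y|}{|z-y|}\leq1+\frac{2r}{|z-y|}.$$
Jensen's inequality for the normalization $\bar\mu$ of $\mu^+$ gives (b), the case $\mu^+=0$ being trivial. Item (c) follows from (b) and Minkowski's inequality.
\end{proof}

\section{Local energy estimates from the stress tensor}\label{sec:energy}

This section is devoted to the following result, which contains Theorem \ref{thm1}(a).

\begin{thm}\label{morrey}
If $\eps$ is small enough, then every $u\in\E_\lambda$ with $\|u\|_{L^2}\leq1$ satisfies
$$\|e(u)\|_{L^\infty}\leq\CC\lambda\qquad\text{and}\qquad\int_{D(\zeta,r)}e(u)\,dA\leq\CC\,\ell(\zeta,r)$$
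for every chart and every disc $D(\zeta,r)\subset D(0,\frac12)$.
\end{thm}

We may assume that $u$ is real. Fix a smooth cutoff $0\leq\chi\leq1$, supported in $D(0,1)$ and equal to $1$ on $D(0,\frac12)$. In a given chart set $v=\chi u$ and $f=(H-\lambda^2)v$. Then $f$ is bounded and
\begin{equation}\label{eq}
\Delta v+\lambda^2e^{2\varphi}v=-e^{2\varphi}f,\qquad\|f\|_{L^2(dA)}\leq\CC\lambda .
\end{equation}
For large $\lambda$ we also have $e(v)\leq4e(u)$. Define
$$T=\lambda^{-2}e^{-\varphi}\nabla v\otimes\nabla v,\qquad\sigma=\tr T+e^\varphi v^2,\qquad\LL=\tr T-e^\varphi v^2,\qquad S=T-\tfrac12\LL\,\mathrm{Id}.$$
Thus $S$ is the stress tensor, $\LL$ is the Lagrangian, and $\sigma=e^\varphi e(v)$. We have $|S|+|\LL|\lesssim\sigma$ and $\int\sigma\leq\CC$. The quantities to be estimated are
$$m(\zeta,r):=\frac1r\int_{D(\zeta,r)}\sigma,\qquad M:=\sup m(\zeta,r),\qquad L:=\sup\|e(u)\|_{L^\infty}.$$
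The suprema run over all such $u$, all charts, and all $\zeta\in\C$ and $r>0$. We let $M_A$ be the first supremum restricted to $\Lambda(\zeta,r)\geq A$.

By \eqref{heat}, $L$ is finite. By Lemma \ref{weight}(c),
\begin{equation}\label{small}
m(\zeta,r)\lesssim L\,\ell(\zeta,r).
\end{equation}
Hence $M$ is finite, $m(\zeta,r)\to0$ as $r\to0$, and $\sup_y\int\sigma/r_y<\infty$.

\subsection{Small scales}

\begin{lem}\label{lemsmall}
For every $k\geq1$,
\begin{equation}\label{dA}
\int_{D(\zeta,r)}e(v)\,dA\lesssim\ell(\zeta,r)\big(k\,m(\zeta,r)+k^{b-1}M\big).
\end{equation}
If $A$ is a large enough constant and $\lambda$ is large, then $L\lesssim\lambda M$ and $M\lesssim_AM_A$. Moreover, for every $y\in\C$,
\begin{equation}\label{log}
m(\zeta,r)\lesssim M\min\big(1,\Lambda(\zeta,r)\big),\qquad\int_{D(\zeta,r)}\frac\sigma{r_y}\lesssim M\log\big(2+\Lambda(\zeta,r)\big).
\end{equation}
\end{lem}

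\begin{proof}
By Lemma \ref{weight}(b), the left side of \eqref{dA} is at most a constant times
$$\frac\ell r\,\sup_y\int_{D(\zeta,r)}\sigma\Big(1+\frac r{r_y}\Big)^b.$$
The region $r_y\geq r/k$ contributes $\lesssim k\,r\,m(\zeta,r)$ to the integral. The dyadic annuli $r_y\simeq s\leq r/k$ contribute $\lesssim\sum_s(r/s)^bsM\lesssim k^{b-1}rM$. This proves \eqref{dA}.

Let $x\in X$ have coordinate $\zeta\in D(0,\frac14)$, and choose $r$ with $\Lambda(\zeta,r)=A$. For large $\lambda$, we have $\chi=1$ on $D(\zeta,r)$. By the lower bound in Lemma \ref{weight}(b), a curve from $x$ which leaves this disc has length $\gtrsim A/\lambda$. So the disc contains $B_X(x,1/\lambda)$ if $A$ is large. Applying \eqref{heat}, and then \eqref{dA} to $\tilde u$, we get
$$L\lesssim\lambda A\big(kM_A+k^{b-1}M\big).$$
With $k=1$ and $A$ fixed, this gives $L\lesssim\lambda M$. By \eqref{small} we also have $M\lesssim M_A+AL/\lambda$. Choosing $k$ large in terms of $A$ gives $M\lesssim_AM_A$.

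The first bound in \eqref{log} now follows from \eqref{small}. The second is clear if $|y-\zeta|\geq2r$. Otherwise the integral is $\lesssim\sum_{j\geq0}m(y,2^{2-j}r)$, and we use the first bound and Lemma \ref{weight}(a).
\end{proof}

\subsection{Two identities}

Let $w:=\lambda^{-1}e^{-\varphi}$ be the local wavelength. By Lemma \ref{weight}(b),
\begin{equation}\label{w}
w\lesssim r/\Lambda(\zeta,r)\qquad\text{on }D(\zeta,r)\cap D(0,1).
\end{equation}

\begin{lem}\label{ident}
Let $Y$ be a vector field and $\Phi$ a function, both locally Lipschitz on $\C\setminus\{\zeta\}$. Assume that $|Y|+r_\zeta|\nabla Y|$, $r_\zeta\Phi$ and $w(|\Phi|+r_\zeta|\nabla\Phi|)$ are bounded on $D(0,1)$. Then, with sup norms taken on $D(0,1)$,
\begin{align}
\Big|\int S:\nabla Y-\int\Big(\int\frac{S(\tau_y,JY)}{r_y}\,dz\Big)d\mu(y)\Big|&\leq\CC\|Y\|_{\infty},\label{id1}\\
\Big|\int\Phi\LL\Big|&\leq\int w\sigma\,|\nabla\Phi-\Phi\nabla\varphi|+\CC\|w\Phi\|_{\infty}.\label{id2}
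\end{align}
\end{lem}

\begin{proof}
Since $\eps<\frac14$, the function $e^\varphi$ is locally in $L^8$ away from $0$. So $v$ is locally in $W^{2,4}\subset C^1$ there. Also $\nabla\varphi\in L^{3/2}_{loc}$ and $e^{-\varphi}$ is bounded. This justifies the computations below when $Y$ and $\Phi$ vanish near $0$ and $\zeta$. The general case follows by cutting off discs of radius $\delta$ around these two points, because $m(0,\delta)+m(\zeta,\delta)\to0$.

Write $S=T^0+\frac12e^\varphi v^2\,\mathrm{Id}$, where $T^0$ is trace free, so that $J^TT^0J=-T^0$. By \eqref{eq},
$$\mathrm{div}\,S=-\lambda^{-2}e^\varphi f\,\nabla v-T^0\nabla\varphi+\tfrac12e^\varphi v^2\nabla\varphi=-\lambda^{-2}e^\varphi f\,\nabla v+J^TSJ\nabla\varphi .$$
Integrate against $Y$ and use $J\nabla\varphi=J\nabla h-\int r_y^{-1}\tau_y\,d\mu(y)$. The terms containing $f$ and $h$ are bounded by $\CC\|Y\|_\infty$, which gives \eqref{id1}.

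For \eqref{id2}, multiply \eqref{eq} by $\lambda^{-2}\Phi e^{-\varphi}v$, integrate by parts, and use $2|v||\nabla v|\leq\lambda\sigma$.
\end{proof}

\begin{lem}\label{lagr}
If $|\Phi|+r_\zeta|\nabla\Phi|\leq1/r_\zeta$, then $|\int\Phi\LL|\lesssim M+\CC$.
\end{lem}

\begin{proof}
Decompose $\Phi$ smoothly into pieces supported where $s/4\leq r_\zeta\leq s$, with $s$ dyadic, and let $\Lambda=\Lambda(\zeta,s)$. If $\Lambda\leq1$, the piece contributes $\lesssim m(\zeta,s)\lesssim M\Lambda$. If $\Lambda>1$, we use \eqref{id2}, \eqref{w} and \eqref{log}, together with $|\nabla\varphi|\leq1+\int r_y^{-1}d|\mu|(y)$. The contribution is then $\lesssim\Lambda^{-1}(M\log(2+\Lambda)+\CC)$. Both bounds are summable, since $\Lambda$ grows geometrically with $s$.
\end{proof}

\subsection{The angular estimate}

By \eqref{log}, the inner integral in \eqref{id1} is at most of order $M\log\lambda$. We now remove the logarithm.

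\begin{definition}
A vector field is \emph{admissible with center $\zeta$} if it has the form $Y=a(r_\zeta)V(\theta_\zeta)$, with $V:\mathbb S^1\to\R^2$, $\|V\|_{C^1}\leq1$ and
$$\|a\|_\infty+\sum_{j\in\mathbb Z}\ \sup_{2^j\leq r\leq2^{j+1}}r|a'(r)|\leq1 .$$
\end{definition}

We use the same word for bounded multiples of such fields. Fix a smooth cutoff $0\leq\vartheta\leq1$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Multiplication of $a$ by $\vartheta(r/R)$ preserves admissibility, uniformly in $R$.

\begin{prop}\label{angular}
If $\eps$ is small enough, then for every admissible field $Y$ and every $y\in\C$,
$$\Big|\int\frac{S(\tau_y,JY)}{r_y}\Big|\lesssim M+\CC .$$
\end{prop}

\begin{proof}
Let $M'$ be the supremum of $|\int r_\zeta^{-1}S(\tau_\zeta,Y)|$ over all $\zeta$ and all admissible $Y$ with center $\zeta$. It is finite by \eqref{small}.

\step1{Change of center.}
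We claim that for every admissible $Y$ with center $\zeta$ and every $y$,
\begin{equation}\label{center}
\Big|\int\frac{S(\tau_y,JY)}{r_y}\Big|\lesssim M+M'.
\end{equation}
We may assume $\delta:=|y-\zeta|>0$. Split the integral with the cutoffs $\vartheta(r_y/\delta)$, $1-\vartheta(r_\zeta/8\delta)$ and their complement.

On the first part $Y=Y(y)+O(r_y/\delta)$. The constant vector contributes $O(M')$, and the error $O(m(y,\delta))$. On the second part $\tau_y/r_y=\tau_\zeta/r_\zeta+O(\delta/r_\zeta^2)$. The main term contributes $O(M')$, and the error $O(\sum_{j\geq0}2^{-j}M)$. On the complement $r_y\simeq\delta$, and the contribution is $O(M)$. This proves \eqref{center}.

\step2{Fields which see the atom only at their center.}
Set $\mathcal R=M+\eps M'+\CC$. Let $a(r)W(\theta)$ be admissible with center $\zeta$. Assume that either $\zeta=0$, or $a$ vanishes for $r\geq\frac34|\zeta|$. We have
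$$S:\nabla(aW)=a'S(n,W)+\frac arS(\tau,W').$$
The integral of the first term is $O(M)$ by admissibility. In \eqref{id1}, the measure $\nu$ contributes $O(\eps M+\eps M')$ by \eqref{center}. If $\zeta\neq0$, the atom contributes $O(m(\zeta,|\zeta|))$. Hence
\begin{equation}\label{W}
\Big|\int\frac arS(\tau,W'-\beta_\zeta JW)\Big|\lesssim\mathcal R .
\end{equation}

First take $W=n$, so that $W'-\beta_\zeta JW=(1-\beta_\zeta)\tau$. Take $a=\tilde a$, where $\tilde a=1$ if $\zeta=0$, and otherwise $\tilde a\geq0$ is a cutoff equal to $1$ for $r\leq|\zeta|/2$. Since $S(\tau,\tau)=T(\tau,\tau)-\frac12\LL$, Lemma \ref{lagr} gives
\begin{equation}\label{pos}
\int\frac{\tilde a}r\,T(\tau,\tau)\lesssim\mathcal R .
\end{equation}
The integrand here is nonnegative.

Now let $aV$ be admissible, with $\zeta=0$ or $a$ supported in $r\leq|\zeta|/2$. Let $\bar V$ be the mean of $V$ and put $c(\theta)=2\bar V\cdot\tau$. Then $V-c\tau$ has mean zero, so we can solve
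$$W'-\beta_\zeta JW=V-c\tau\qquad\text{with}\quad\|W\|_{C^1}\lesssim1.$$
Indeed, in complex notation this amounts to dividing the $k$-th Fourier coefficient by $i(k-\beta_\zeta)$ for $k\neq0$, and $0\leq\beta_\zeta\leq b$. By \eqref{W}, Lemma \ref{lagr} and \eqref{pos},
\begin{equation}\label{loc}
\Big|\int\frac arS(\tau,V)\Big|\lesssim\mathcal R+\Big|\int\frac{ac}r\Big(T(\tau,\tau)-\frac\LL2\Big)\Big|\lesssim\mathcal R .
\end{equation}

\step3{Conclusion.}
Let $aV$ be admissible with center $\zeta\neq0$. Split $a$ into three parts, supported in $r\leq|\zeta|/2$, in $|\zeta|/4\leq r\leq4|\zeta|$ and in $r\geq2|\zeta|$. The first is covered by \eqref{loc}, and the second contributes $O(M)$. For the third, we move the center from $\zeta$ to $0$. This changes the tensor $r^{-1}a\,\tau\otimes V$ by $O(|\zeta|/|z|^2)$, on a set where $|z|\geq|\zeta|$. The change costs $O(M)$, and then \eqref{loc} applies.

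We have shown that $M'\lesssim M+\eps M'+\CC$. For small $\eps$ this gives $M'\lesssim M+\CC$, and we conclude by \eqref{center}.
\end{proof}

\subsection{The radial multiplier}

\begin{proof}[Proof of Theorem \ref{morrey}]
Fix a smooth, concave, nondecreasing function $\psi$, with $\psi(t)=t$ for $t\leq1$ and $\psi$ constant for $t\geq2$. Given a center $\zeta$ and $R>0$ with $\Lambda(\zeta,R)\geq1$, set
$$t=(r/R)^{1-\beta_\zeta},\qquad Y=\psi(t)\,n,\qquad\Phi=\frac{\psi(t)}r,\qquad\alpha=\frac{t\psi'(t)}r .$$
The field $Y$ is admissible. We have $0\leq\alpha\leq\Phi$, and $\alpha\geq1/R$ on $D(\zeta,R)$. Moreover
\begin{equation}\label{strain}
S:\nabla Y-\beta_\zeta\frac{S(\tau,JY)}r=(1-\beta_\zeta)\big(\alpha S(n,n)+\Phi S(\tau,\tau)\big)\geq\frac{1-\beta_\zeta}2\big(\alpha\sigma-\Phi\LL\big).
\end{equation}
For the inequality we used $\tr S=\frac12(\sigma-\LL)$ and $S(\tau,\tau)\geq-\frac12\LL$.

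\step1{The center $\zeta=0$.}
By \eqref{id1}, \eqref{strain} and Proposition \ref{angular},
$$m(0,R)\lesssim\Big|\int\Phi\LL\Big|+\eps M+\CC .$$
We estimate the integral by \eqref{id2}. Lemma \ref{weight}(a) gives $\Lambda(0,r)\geq t\Lambda(0,R)$ for $r\leq R$. With \eqref{w}, this yields
$$w\Phi\lesssim\frac1{\Lambda(0,\max(r,R))}.$$
The function $r^\beta\Phi$ is constant for $r\leq R$. So the atom cancels there, and
$$|\nabla\Phi-\Phi\nabla\varphi|\lesssim r^{-2}\mathbf 1_{r\geq R}+\Phi\Big(1+\int\frac{d|\nu|(y)}{r_y}\Big).$$
Write $\Lambda_j=\Lambda(0,2^jR)$. By \eqref{log},
$$\Big|\int\Phi\LL\Big|\lesssim\sum_{j\geq0}\Lambda_j^{-1}\Big(m(0,2^jR)+\eps M\log(2+\Lambda_j)+\CC\Big).$$
Therefore
\begin{equation}\label{boot}
m(0,R)\lesssim\Lambda(0,R)^{-1}\sup_{r\geq R}m(0,r)+\eps M+\CC .
\end{equation}
Take the supremum over all $R$ with $\Lambda(0,R)\geq A_0$. If the constant $A_0$ is large, the first term on the right is absorbed, and
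\begin{equation}\label{zero}
m(0,R)\lesssim\eps M+\CC\qquad\text{whenever }\Lambda(0,R)\geq A_0 .
\end{equation}

\step2{The other centers.}
Let $\zeta\neq0$ and $\Lambda(\zeta,R)\geq A$, where $A$ is a constant much larger than $A_0$. If $R>|\zeta|/8$, then $m(\zeta,R)\leq9\,m(0,9R)$, and \eqref{zero} applies by Lemma \ref{weight}(a).

If $R\leq|\zeta|/8$, we repeat Step 1 with $\beta_\zeta=0$, after multiplying $Y$, $\Phi$ and $\alpha$ by $\vartheta(r_\zeta/|\zeta|)$. The new terms in \eqref{id1} and \eqref{id2} come from the derivative of this cutoff and from the atom at $0$. They are
$$\lesssim m(\zeta,|\zeta|/2)\lesssim m(0,2|\zeta|),$$
which is again controlled by \eqref{zero}.

So in both cases \eqref{boot} holds with $\zeta$ in place of $0$. For $A$ large we absorb its first term as before, and obtain $M_A\lesssim\eps M+\CC$.

\step3{Conclusion.}
The constant $A$ is now fixed, independently of $\eps$. By Lemma \ref{lemsmall}, $M\lesssim M_A\lesssim\eps M+\CC$. We choose $\eps$ small, then the charts, and then $\lambda$ large. It follows that $M\leq\CC$. The theorem follows from $L\lesssim\lambda M$ and \eqref{dA}.
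\end{proof}

\section{Application to Strichartz estimates}\label{sec:str}

From now on the charts are fixed, and all constants may depend on them. With $D_t=-i\partial_t$, we treat both equations at once by setting
$$(\omega(H),\Theta)=(H/\lambda,\ \lambda D_t)\ \text{ and }p>2,\qquad\text{or}\qquad(\omega(H),\Theta)=(\sqrt H,\ D_t^2)\ \text{ and }p\geq4 .$$

\begin{thm}\label{dyadic}
If $f$ has its $\sqrt H$-spectrum in $[\lambda/2,2\lambda]$, then for every $\delta>0$
$$\|e^{it\omega(H)}f\|_{L^p([0,1],L^\infty)}\lesssim_\delta\lambda^{1-\frac1{2p}+\delta}\|f\|_{L^2}.$$
\end{thm}

We first put the Euclidean estimates in a convenient form.

\begin{lem}\label{euclid}
Let $U\in L^2(\R,H^2(\R^2))$ have its time frequencies in $[\lambda/8,8\lambda]$, and let $\ell\geq1/\lambda$. Then
$$\|U\|_{L^p_tL^\infty_x}\lesssim\lambda^{1-\frac1p}\Big(\ell^{-\frac12}\|U\|_{L^2_{t,x}}+\ell^{\frac12}\lambda^{-1}\|(\Delta+\Theta)U\|_{L^2_{t,x}}\Big).$$
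\end{lem}

\begin{proof}
Let $G=(\Delta+\Theta)U$. On the spatial frequencies $|\xi|>16\lambda$, the symbol of $\Delta+\Theta$ has size $|\xi|^2$. So this part of $U$ is $O(\lambda^{-1}\|G\|_{L^2})$ in $L^2_tL^\infty_x$. Bernstein's inequality in time then gives the desired bound for it.

For the remaining part we have $\|(D_t-\omega(-\Delta))U\|_{L^2}\lesssim\lambda^{-1}\|G\|_{L^2}$, by Plancherel's theorem. The Euclidean Strichartz estimates \cite{KT} and Bernstein's inequality bound $e^{it\omega(-\Delta)}$ from $L^2$ to $L^p_tL^\infty_x$ by $C\lambda^{1-1/p}$ on these frequencies. We apply Duhamel's formula on time intervals of length $\ell$, average over the initial time in each interval, and sum using $p\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyadic}]
Assume $\|f\|_{L^2}=1$ and $\delta<\frac12$. Let $\phi$ be a Schwartz function with $|\phi|\geq1$ on $[0,1]$ and with $\widehat\phi$ supported in $[-1,1]$. Set
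$$u=\phi(t)e^{it\omega(H)}f,\qquad F=(H-\Theta)u,\qquad\mathbf e=\int_\R\big(e(u)+\lambda^{-4}|Hu|^2+\lambda^{-2}|F|^2\big)\,dt .$$
At each time frequency, the Fourier transforms of $u$, $\lambda^{-2}Hu$ and $\lambda^{-1}F$ lie in a sum of boundedly many clusters $\E_{\lambda'}$ with $\lambda'\simeq\lambda$. The three functions are $O(1)$ in $L^2_{t,x}$. By Plancherel's theorem and Theorem \ref{morrey},
\begin{equation}\label{ee}
\int_X\mathbf e\,dA\lesssim1,\qquad\|\mathbf e\|_{L^\infty}\lesssim\lambda,\qquad\int_D\mathbf e\,dA\lesssim\ell(D)\quad\text{for discs }D\subset D(0,\tfrac12).
\end{equation}

Fix a chart, a large constant $N$ and a small constant $r_0$. For a dyadic square $Q$ of side $r\leq r_0$ meeting $D(0,\frac14)$, let $D$ be the concentric disc of radius $r$. Write
$$\ell=\ell(D),\qquad\Lambda=\lambda\ell,\qquad\kappa=|\mu|(ND),\qquad I_Q=\int_\R\|u(t)\|_{L^\infty(Q)}^p\,dt .$$
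We call $Q$ \emph{small} if $\Lambda\leq\lambda^\delta$, and \emph{flat} if it is not small and $\kappa\Lambda\leq1$.

\step1{Small squares.}
Choose $\gamma\in(2,p]$ with $\gamma b<2$. By \eqref{ee} and Bernstein's inequality in time, at almost every point
$$\int_\R\big(|u|^\gamma+\lambda^{-\gamma}|\nabla_Xu|^\gamma\big)dt\lesssim\lambda^{\gamma-1}.$$
The embedding $W^{1,\gamma}(D)\subset L^\infty(D)$ gives
$$\|u(t)\|^\gamma_{L^\infty(Q)}\lesssim r^{-2}\int_D\big(|u|^\gamma+r^\gamma e^{\gamma\varphi}|\nabla_Xu|^\gamma\big).$$
We integrate in time and use Lemma \ref{weight}(c). Since $\|u(t)\|_{L^\infty}\lesssim\lambda$, we obtain
\begin{equation}\label{Qs}
I_Q\lesssim\lambda^{p-1}(1+\Lambda^\gamma)\lesssim\lambda^{p-1+p\delta}.
\end{equation}

\step2{Flat squares.}
Here $\kappa\leq\lambda^{-\delta}$. On $2D$ write
$$\varphi=h_Q+\psi,\qquad\psi(z)=-\int_{ND}\log\frac{|z-y|}r\,d\mu(y).$$
The function $h_Q$ is harmonic, and $r|\nabla h_Q|\leq\frac1{100}$ if $N$ is large and $r_0$ is small. If $\kappa=0$ then $\psi=0$. Otherwise Jensen's inequality gives $\int_{2D}e^{|\psi|/\kappa}\lesssim r^2$. Hence $e^{h_Q}\simeq\ell/r$, by Lemma \ref{weight}. Moreover the set $Z=\{|\psi|>20\kappa\log\lambda\}\subset2D$ satisfies
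\begin{equation}\label{Z}
\int_Ze^{4|\psi|}\lesssim r^2\lambda^{-10}.
\end{equation}
Outside $Z$ we have $e^\psi\simeq1$ and $|e^{2\psi}-1|\lesssim\Lambda^{-1}\log\lambda$.

Let $\Xi$ be holomorphic on $2D$ with $|\Xi'|=e^{h_Q}$. Since $\Xi'$ is nearly constant, $\Xi$ is a coordinate, and in this coordinate $H=-e^{-2\psi}\Delta$. Let $\chi_Q$ be a cutoff equal to $1$ on $D$ and supported in $2D$, with derivatives $O(\ell^{-1})$ and $O(\ell^{-2})$ of first and second order in $\Xi$. Then $U=\chi_Qu$ satisfies, in this coordinate,
$$-(\Delta+\Theta)U=\chi_QF+\chi_Q(e^{2\psi}-1)Hu-2\nabla\chi_Q\cdot\nabla u-u\,\Delta\chi_Q .$$
We apply Lemma \ref{euclid}. Outside $Z$, the measure $dA$ is comparable to Lebesgue measure in $\Xi$. On $Z$ we use \eqref{Z} and $\mathbf e\lesssim\lambda$. The Dirichlet integral is conformally invariant. We find
$$I_Q^{2/p}\lesssim\lambda^{2-\frac2p}(\log\lambda)^2E_Q,\qquad E_Q:=\frac1\ell\int_{2D}\mathbf e\,dA+\ell^2 .$$
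By \eqref{ee}, $E_Q\lesssim1$. As $p\geq2$, it follows that
\begin{equation}\label{Qf}
I_Q\lesssim\lambda^{p-1+p\delta}E_Q\lesssim\lambda^{p-1+p\delta}.
\end{equation}

\step3{Counting.}
Start from the squares of side $r_0$ which meet $D(0,\frac14)$. Subdivide each square until it is small or flat, discarding those which miss $D(0,\frac14)$. By Lemma \ref{weight}(a), this stops after $O(\log\lambda)$ generations. Within one generation the discs $ND$ have bounded overlap.

Consider the final squares of one generation. If $\Lambda\leq\lambda^{1/2}$, the parent square was neither small nor flat, so its value of $\kappa$ is $\gtrsim\lambda^{-1/2}$. There are therefore $O(\lambda^{1/2})$ such squares, and each satisfies \eqref{Qs} or \eqref{Qf}. If $\Lambda>\lambda^{1/2}$, the square is flat and $1/\ell<\lambda^{1/2}$. Also $\ell^2\lesssim\int_QdA$ by Lemma \ref{weight}(b). So the sum of $E_Q$ over these squares is $O(\lambda^{1/2})$, by \eqref{ee}.

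Summing over generations and charts,
$$\|u\|^p_{L^p_tL^\infty_x}\leq\sum_QI_Q\lesssim\lambda^{p-\frac12+p\delta}\log\lambda .$$
Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(b)]
In the Schr\"odinger case, rescale time and add up $O(\lambda)$ intervals of length $1/\lambda$. This shows that the bound of Theorem \ref{dyadic} also holds for $e^{itH}$ on $[0,1]$. By H\"older's inequality in time, it extends to $p=2$.

Now let $\theta=1-\frac2q$. The assumptions on $(p,q)$ say that $\theta p\geq2$ in the Schr\"odinger case and $\theta p\geq4$ in the wave case. We use $\|u\|_{L^q}\leq\|u\|_{L^2}^{1-\theta}\|u\|_{L^\infty}^\theta$ and the preceding bound with exponent $\theta p$. This gives the factor $\lambda^{\theta-\frac1{2p}+\delta}$ for each dyadic piece of $f$. The pieces can be summed because $s>\theta-\frac1{2p}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nls}]
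We follow the argument of \cite{BGT}. For $T\leq1$ let $\mathcal Y=C([0,T],W^{1,2})\cap L^p([0,T],L^\infty)$. Theorem \ref{thm1}(b) applies with $q=\infty$ and $s=1$. Hence the linear flow maps $W^{1,2}$ to $\mathcal Y$, and the Duhamel operator maps $L^1_tW^{1,2}$ to $\mathcal Y$. By the chain rule and H\"older's inequality,
$$\big\||u|^{2n}u-|v|^{2n}v\big\|_{L^1_tW^{1,2}}\lesssim T^{1-\frac{2n}p}\big(\|u\|_{\mathcal Y}+\|v\|_{\mathcal Y}\big)^{2n}\|u-v\|_{\mathcal Y}.$$
The contraction principle gives a unique local solution with Lipschitz dependence, on a time depending only on the $W^{1,2}$ norm of the datum. Conservation of mass and energy makes it global.
\end{proof}

\section{The higher dimensional case}\label{sec:high}

Let $d\geq3$. For a smooth function $\psi$ on $\mathbb S^d$ and a $g_0$-unit vector $\xi$, the conformal change formula reads
\begin{equation}\label{ric}
\Ric_{e^{2\psi}g_0}(\xi,\xi)=d-1-(d-2)\Hess\psi(\xi,\xi)-\Delta_{g_0}\psi-(d-2)\big(|\nabla\psi|^2-(\xi\psi)^2\big).
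\end{equation}
The right side is a \emph{concave} function of $\psi$.

\subsection{A ridge with positive Ricci curvature}

Let $\Gamma$ be a great circle and let $t$ be the distance to $\Gamma$. For $0<\delta\leq1$, the function
$$F_\delta:=(\sin^2t+\delta^2)^{3/8}$$
is smooth on $\mathbb S^d$.

\begin{lem}\label{ridge}
With $c=\frac1{2d}$, the metric $e^{-2cF_\delta}g_0$ has nonnegative Ricci curvature for every $\delta$.
\end{lem}

\begin{proof}
Put $q=\sin^2t+\delta^2$, $P=\frac34q^{-5/8}\cos^2t$ and $Q=\frac34q^{-5/8}\sin^2t\leq1$. We have
$$g_0=dt^2+\cos^2t\,d\theta^2+\sin^2t\,g_{\mathbb S^{d-2}}.$$
So the eigenvalues of $\Hess F_\delta$ are $F_\delta'\cot t=P$, with multiplicity $d-2$, together with $-F_\delta'\tan t=-Q$ and
$$F_\delta''=P\Big(1-\frac{5\sin^2t}{4q}\Big)-Q\geq-\frac P4-1 .$$
Moreover $|\nabla F_\delta|^2=PQ\leq P$. By \eqref{ric},
$$\Ric(\xi,\xi)\geq d-1-cd+cP\Big(\frac{3d-7}4-(d-2)c\Big)\geq0 .\qedhere$$
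\end{proof}

\begin{rem}
This is the only place where $d\geq3$ is used. For the profile $t^\alpha$, the leading radial curvature has the sign of $(d-1)\alpha-1$. The trapping argument below needs $\alpha<1$, and the two requirements are compatible only when $d\geq3$.
\end{rem}

\subsection{Construction of the metric}

We use stereographic coordinates $x=(x',x'')\in\R^2\times\R^{d-2}$, in which $\Gamma$ is the unit circle of $\R^2\times\{0\}$. For a small $\eta'>0$ and $k\geq1$, set
$$\eps_k=\eta'k^{-3},\qquad\rho_k=\eps_k^5,\qquad\delta_k=\rho_k^2 .$$
The pullback of $e^{-2cF_{\delta_k}}g_0$ by the conformal map $x\mapsto4^kx$ is $e^{2\psi_k}g_0$, where
$$\psi_k(x)=\log\frac{4^{-k}(1+|x|^2)}{16^{-k}+|x|^2}-cF_{\delta_k}(4^kx).$$
Each $\psi_k$ is smooth on $\mathbb S^d$, and $|\psi_k|\lesssim k$. We define
$$g=e^{2\psi}g_0,\qquad\psi=\sum_{k\geq1}\eps_k\psi_k .$$

\begin{proof}[Proof of Theorem \ref{thm2}(a)]
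The series converges uniformly, and $|\psi|\lesssim\eta'$. On compact subsets of $\mathbb S^d\setminus\{x=0\}$, the derivatives of $\psi_k$ are bounded uniformly in $k$. So $g$ is smooth there.

Each partial sum is a convex combination of $0$ and of the $\psi_k$. By Lemma \ref{ridge} and the concavity of \eqref{ric}, the corresponding smooth metric satisfies
$$\Ric\geq\Big(1-\sum_k\eps_k\Big)(d-1)g_0.$$
It remains to take $\eta'$ small and to use the stability of the $\RCD$ condition \cite{EKS,DG}.
\end{proof}

\subsection{Trapped waves}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
The metric $g$ is invariant under rotations of $x'$. Thus $g=f^2d\theta^2+g'$, where $\theta$ is the polar angle of $x'$ and $f=2e^\psi|x'|/(1+|x|^2)$. Fix a large $k$. Write $\eps=\eps_k$, $\rho=\rho_k$, $y=4^kx$, and let $\varrho$ be the Euclidean distance from $y$ to $\Gamma$. Let $U=\{\varrho<2\rho\}$.

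\step1{A potential well.}
For $j\neq k$, the image of $U$ under $x\mapsto4^jx$ stays at a fixed distance from $\Gamma$. So $|\nabla_y\psi_j|\lesssim1$ on $U$. It follows that, for some constant $f_k\simeq4^{-k}$,
$$\log f=\log f_k-c\,\eps F_{\delta_k}(y)+O(\varrho)\quad\text{on }U,\qquad F_{\delta_k}\simeq(\varrho^2+\rho^4)^{3/8}.$$
Since $\eps\rho^{3/4}=\eps^{-1/4}\rho$ is much larger than $\rho$, we get
\begin{equation}\label{well}
f=f_k(1+o(\rho))\quad\text{if }\varrho\leq\rho^2,\qquad\qquad f\leq f_k(1-\rho)\quad\text{if }\rho\leq\varrho<2\rho .
\end{equation}

Let $n=\lceil\rho^{-3}\rceil$. Let $v$ be a normalized lowest Dirichlet eigenfunction on $U$ among the functions with angular dependence $e^{in\theta}$, and call its eigenvalue $\lambda_k^2$. A test function supported in $\{\varrho<\rho^2\}$ gives
$$\lambda_k^2\leq\frac{n^2}{f_k^2}(1+o(\rho))+\frac C{f_k^2\rho^4}=\frac{n^2}{f_k^2}(1+o(\rho)).$$
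Since $f\simeq f_k$ on $U$, we have $\lambda_k\simeq n/f_k\simeq4^kk^{45}$. By \eqref{well},
\begin{equation}\label{barrier}
\frac{n^2}{f^2}-\lambda_k^2\geq\frac{\rho n^2}{f_k^2}\qquad\text{if }\rho\leq\varrho<2\rho .
\end{equation}

\step2{Decay across the barrier.}
We use Agmon's argument. Let $\Psi=\exp(c_1n\rho^{1/2}(\varrho-\rho)_+)-1$, where $c_1>0$ is a small constant. Testing the equation of $v$ against $\Psi^2v$ gives, with integrals taken for the volume of $g$,
$$\int|\nabla_{g'}(\Psi v)|^2+\Big(\frac{n^2}{f^2}-\lambda_k^2\Big)\Psi^2|v|^2=\int|\nabla_g\Psi|^2|v|^2\leq Cc_1^2\,\frac{\rho n^2}{f_k^2}\int(\Psi+1)^2|v|^2 .$$
The function $\Psi$ vanishes for $\varrho\leq\rho$, so \eqref{barrier} lets us absorb the term in $\Psi^2$ on the right. On $\{\varrho\geq3\rho/2\}$ we have $\Psi\geq\exp(c'\rho^{-3/2})\geq\exp(c''k^{22})$. Hence the $H^1$ norm of $v$ on this set is $O(\lambda_k^{-N})$ for every $N$.

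Let $\chi$ be a smooth function of $\varrho$, supported in $U$ and equal to $1$ for $\varrho\leq3\rho/2$. The coefficients of $[H,\chi]$ are bounded by a power of $\lambda_k$. So for every $N$,
$$\|(H-\lambda_k^2)(\chi v)\|_{L^2}=O(\lambda_k^{-N}),\qquad\|\chi v\|_{L^2}\to1 .$$

\step3{Conclusion.}
Let $u_k$ be the normalized projection of $\chi v$ on the spectral window $|H-\lambda_k^2|\leq\lambda_k^{-N}$. By Step 2, applied with a larger exponent, $\|u_k-\chi v\|_{L^2}\to0$. For $|t|\leq1$, both $e^{itH}u_k$ and $e^{it\sqrt H}u_k$ are within $o(1)$ in $L^2$ of a unimodular multiple of $u_k$. So their $L^2(U)$ norms are at least $\frac12$. The volume of $U$ is $O(4^{-kd})$. By H\"older's inequality, their $L^q$ norms are $\gtrsim4^{kd(\frac12-\frac1q)}$. We conclude since $4^k\simeq\lambda_k(\log\lambda_k)^{-45}$.
\end{proof}

\begin{rem}
The proof applies, with the same constants, to any partial sum containing the $k$-th term. So on \emph{smooth} manifolds of dimension $d\geq3$, the constant in an estimate below the Sobolev exponent cannot be controlled by a lower Ricci bound, the volume and the diameter.
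\end{rem}

\end{document}
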